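\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qu}{\mathbb{H}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Do}{\mathcal{D}}
\newcommand{\Ta}{\mathcal{T}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\Id}{\mathfrak{N}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

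\title{Spectral gap for the quantum representations of\\ mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the $\SU(2)$ quantum representations of the mapping class group of a surface of genus at least two. When the surface has marked points, colored by the fundamental representation, we prove that the action on traceless endomorphisms has a spectral gap which is uniform in the level. For a closed surface we prove the same once a fixed finite set of curve operators is adjoined. In the classical limit, we deduce that the action of the mapping class group on the moduli space of flat $\SU(2)$-bundles has a spectral gap.
\end{abstract}

The Witten-Reshetikhin-Turaev theory \cite{Wi}, \cite{ReTu} attaches to a surface a sequence of Hilbert spaces $V_k$, on which the mapping class group acts by projective unitary transformations. As the level $k$ grows, these actions approach the action of the group on the moduli space of flat bundles. Charles made this precise for the torus \cite{Ch1}, and for smooth moduli spaces in higher genus \cite{Ch2}, by showing that mapping classes act as Fourier integral operators. Such results describe one mapping class at a time. Here we ask about the whole group: does it mix the spaces $V_k$ at a rate independent of $k$?

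For the torus the answer comes from arithmetic. The representations factor through congruence quotients of $\SL(2,\Z)$, so Selberg's theorem \cite{Se} gives a uniform gap on $\End V_k$, away from the fixed vectors. In higher genus there is no such tool. Almost invariant vectors in quantum representations were studied, with Kazhdan's property (T) in view, by Freedman and Krushkal \cite{FrKr} in genus zero and one and by Andersen \cite{An} in higher genus. The irreducibility theorems of Roberts \cite{Ro} and of Koberda and Santharoubane \cite{KoSa} give a gap at each level where they apply, but no control as the level grows. On the classical side, Goldman \cite{Go2} proved that the action on the $\SU(2)$ moduli space is ergodic, and March\'e and Narimannejad \cite{MaNa} showed that the space of $L^2$ functions on it is a limit of the spaces $\End V_k$. Ergodicity does not exclude almost invariant functions. To our knowledge neither the quantum nor the classical gap was known in genus $\geqslant 2$.

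Our main result, theorem \ref{theo:marked}, is a uniform gap for surfaces of genus $\geqslant 2$ with marked points. In other words, a fixed set of mapping classes gives a family of quantum expanders. For closed surfaces we obtain a uniform gap for mapping classes and curve operators together (theorem \ref{theo:closed}). This is enough to prove that Goldman's action has a spectral gap (theorem \ref{theo:classical}). We do not know whether the curve operators can be removed from theorem \ref{theo:closed}, and we treat only the group $\SU(2)$.

The underlying mechanism is that of Margulis's expanders \cite{Mar}, in the form given by Burger \cite{Bu}, and of their quantum version \cite{GrEi}: a Dehn twist shears the space of frequencies, and the only recurrent directions of a shear are the ones it fixes. Expansion of covectors was also used by DeWitt and Dolgopyat \cite{DeDo} to obtain essential spectral gaps on Sobolev spaces. In our setting there is no Fourier transform, the moduli space is singular, and a vector may live at any scale down to the Planck scale. We replace recurrence by a commutator estimate, in the spirit of Mourre \cite{Mo}, which treats all scales at once. We use it twice, first transversally to the reducible representations and then transversally to the diagonal.

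Section \ref{sec:results} contains the statements. In section \ref{sec:tangles} we collect the properties of the theory that we need. In section \ref{sec:limit} we pass to the large level limit and reduce all the results to one theorem on invariant vectors. Its proof has three steps. An invariant vector does not concentrate on the reducible representations (section \ref{sec:reducible}), it then has zero frequency (section \ref{sec:frequency}), and it is therefore a scalar (section \ref{sec:scalar}). One appendix recalls two matrix coefficients and another lists the notations.

\section{Spectral gap of the quantum representations} \label{sec:results}

Let $\Si$ be a closed connected oriented surface of genus $g \geqslant 2$. Let $P \subset \Si$ be a finite set of even cardinality $s$, possibly empty, and let $\Ga$ be the pure mapping class group of $(\Si,P)$. We fix a finite generating set $\mathcal{G}$ of $\Ga$.

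Let $V_k$ be the Hilbert space of $(\Si,P)$ in the $\SU(2)$ theory at level $k-2$, the points of $P$ being framed and colored by $\C^2$. Denote by $\rho_k$ the projective representation of $\Ga$ on $V_k$. Then $\Ga$ acts on $\End V_k$ by $\varphi . X = \rho_k(\varphi) X \rho_k(\varphi)^{-1}$. This action preserves the norm
$$ \| X \|^2 = \frac{\tr (X^*X)}{\dim V_k} .$$

\begin{theo} \label{theo:marked}
Assume that $P$ is not empty. There exist $\ep>0$ and $k_0$ such that for every $k \geqslant k_0$ and every traceless $X \in \End V_k$,
$$ \max_{\varphi \in \mathcal{G}} \| \varphi . X - X \| \geqslant \ep \| X \| .$$
\end{theo}

Let $M = \Hom(\pi_1 \Si, \SU(2))/\SU(2)$ and let $\nu$ be its Liouville measure, normalized to have mass one. A closed curve $\ga$ defines a function $t_\ga$ on $M$, the trace of the holonomy. These functions generate an algebra $R$. A simple closed curve $\ga \subset \Si \setminus P$ colored by $\C^2$ defines a curve operator $T(\ga) \in \End V_k$.

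\begin{theo} \label{theo:closed}
Assume that $P$ is empty. Let $\mathcal{C}$ be a finite set of simple closed curves whose trace functions generate $R$. There exist $\ep>0$ and $k_0$ such that for every $k \geqslant k_0$ and every traceless $X \in \End V_k$,
$$ \max_{\varphi \in \mathcal{G}} \| \varphi . X - X \| + \max_{\ga \in \mathcal{C}} \| [T(\ga), X] \| \geqslant \ep \| X \| .$$
\end{theo}

The second term is $O(k^{-1})$ when $X$ is itself a curve operator, so it disappears in the classical limit. This leads to the following result.

\begin{theo} \label{theo:classical}
Assume that $P$ is empty. There exists $\ep>0$ such that for every $f \in L^2(M,\nu)$ with $\int f \, d\nu = 0$,
$$ \max_{\varphi \in \mathcal{G}} \| f \circ \varphi^{-1} - f \|_{L^2} \geqslant \ep \| f \|_{L^2} .$$
\end{theo}

Theorem \ref{theo:marked} has a consequence for random mapping classes. Let $w_L$ be a product of $L$ independent steps. Each step is the identity with probability $1/2$, and is otherwise $\varphi^{\pm 1}$ with the sign and $\varphi \in \mathcal{G}$ chosen uniformly.

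\begin{cor} \label{cor:random}
Assume that $P$ is not empty. There exists $\lambda<1$ such that for all $k \geqslant k_0$, all $L$ and all unit vectors $u,v \in V_k$,
$$ \Bigl| \, \mathbb{E} \, |\langle \rho_k(w_L) u, v \rangle|^2 - \frac{1}{\dim V_k} \Bigr| \leqslant \lambda^L .$$
\end{cor}

If $u$ and $v$ come from handlebodies containing trivial arcs, this scalar product is a normalized quantum invariant of a random link in bridge position in a random three-manifold. Since $\dim V_k = O(k^{3g-3})$, its mean square reaches its limiting value after $O(\log k)$ steps. For random Heegaard splittings at a fixed level, see Dunfield and Wong \cite{DuWo}.

\section{Tangles and curve operators} \label{sec:tangles}

\subsection{The moduli space} \label{sec:moduli}

Write $\Pi = \pi_1 \Si$. Let $Z \subset M$ be the set of reducible classes and let $M^* = M \setminus Z$. We use the following standard facts, cf. \cite{Go1}, \cite{GoXi}, \cite{ChMa}.
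\begin{itemize}
\item[(M1)] $M^*$ is a connected real analytic symplectic manifold.
\item[(M2)] The complex algebra $R$ is generated by the $t_\ga$, where $\ga$ runs over a finite set of simple closed curves. Any such set $F$ embeds $M$ in $\R^F$, and $M^*$ as a submanifold. The conormal spaces of $M^*$ are spanned by the differentials of the polynomial relations among the $t_\ga$, $\ga \in F$.
\item[(M3)] The products $\prod t_{\ga_i}$, indexed by the isotopy classes of multicurves $\bigcup \ga_i$ without contractible component, form a basis of $R$.
\end{itemize}
The last assertion of (M2) expresses that the complex character variety is smooth at the irreducible points. By (M1), a non-zero element of $R$ vanishes only on a $\nu$-null set.

\subsection{Tangle operators} \label{sec:operators}

Set $\hbar = \pi/k$. All operators below are families indexed by $k$. A family of operators is called bounded, or $O(\hbar)$, when its operator norm is so. The facts in this subsection are part of the construction of the theory \cite{Tu1}, \cite{BHMV}.

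A framed tangle in $\Si \times [0,1]$, colored by $\C^2$, defines an operator between the spaces attached to its two ends. The mirror image defines the adjoint. Braids act unitarily, and the creation of a pair of points is $(2\cos \hbar)^{1/2}$ times an isometry. So the operator of any fixed tangle is bounded.

Let $\Ta$ be the algebra of finite linear combinations of tangles from $P$ to $P$, with coefficients analytic in $\hbar$ near $0$. Let $\Sk \subset \Ta$ be the subalgebra spanned by the links in $(\Si \setminus P)\times [0,1]$, the marked strands being vertical. Up to the sign $(-1)^{\#L}$, a link $L$ acts by its Kauffman bracket at $-e^{i\hbar/2}$. So $\Sk$ is spanned by multicurves. A change of framing multiplies a tangle by a power of $e^{3i\hbar/2}$. Modulo $\hbar^2\Ta$, a crossing change modifies a tangle by $\pm 2i\hbar$ times the same tangle with
\begin{equation} \label{eq:Omega}
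\Om = \text{flip} - \tfrac{1}{2} \in \End(\C^2 \otimes \C^2)
\end{equation}
inserted at the crossing. Hence modulo $\hbar \Ta$ a tangle depends only on its homotopy class in $\Si$, and the skein relation becomes the Cayley-Hamilton identity.

The \emph{symbol} $\si(S) \in R$ of $S \in \Sk$ is obtained by setting $\hbar = 0$ and replacing each link by the product of the trace functions of its components. We write $T(f)$ for any element of $\Sk$ with symbol $f$.

A simple closed curve $\ga \subset \Si \setminus P$ splits $V_k$ orthogonally according to the color of $\ga$. Let $n_\ga$ be the operator equal to $n$ on the summand of the $n$-dimensional color, $1 \leqslant n \leqslant k-1$, and let $\ell_\ga = \hbar n_\ga$. The curve operator and the Dehn twist $\tau_\ga$ are given by
\begin{equation} \label{eq:twist}
T(\ga) = 2 \cos \ell_\ga , \qquad \rho_k(\tau_\ga) = \exp \bigl( i \ell_\ga^2 / 2\hbar \bigr).
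\end{equation}
The second formula fixes the scalar ambiguity and the direction of the twist.

\begin{lem} \label{lem:symbol}
\begin{enumerate}
\item[(i)] If $S \in \Sk$ has symbol $0$, then $S \in \hbar \Ta$.
\item[(ii)] We have $[\Sk, \Ta] \subset \hbar \Ta$. For $S,S' \in \Sk$, we have $[S,S'] = \frac{\hbar}{i} S''$ with $S'' \in \Sk$ and $\si(S'') = \{ \si(S), \si(S') \}$. Here the bracket is a fixed non-zero multiple of the Poisson bracket of $M^*$.
\item[(iii)] Let $y \in \Ta$ and let $\ga$ be a simple closed curve. Then $y = \sum_{|j| \leqslant J} y_j$, where $J$ does not depend on $k$, and $y_j$ is bounded and increases $n_\ga$ by $j$. In particular $[h(\ell_\ga), y] = O(\hbar)$ for any Lipschitz function $h$.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo $\hbar\Ta$, a link can be moved across the marked strands and reduced to a combination of multicurves of $\Si$. So (i) follows from (M3). The two orders of a product differ by crossing changes, which gives (ii); the identification with Goldman's bracket is in \cite{Tu2}. In (iii), $J$ is the number of times the tangles of $y$ cross $\ga \times [0,1]$, since each crossing changes the color by $\pm 1$. The $y_j$ are the Fourier coefficients of $t \mapsto e^{itn_\ga} y e^{-itn_\ga}$, so they are bounded.
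\end{proof}

\subsection{Pushing a marked point} \label{sec:push}

Let $\Qu$ be the quotient of the group algebra $\R[\Pi]$ by the relations which make every $\be + \be^{-1}$ central, cf. \cite{BrHi}. It has an anti-involution with $\bar{\be} = \be^{-1}$. The element $\tr x = x + \bar{x}$ is central, and $\tr (xy) = \tr (yx)$. We denote by $t_x \in R$ the linear extension of $\be \mapsto t_\be$.

Put the base point of $\Pi$ in a disc containing the marked points. Pushing a marked point $p$ along a loop $\be$ defines a unitary operator $U(\be) \in \Ta$. Up to a scalar, it is the image by $\rho_k$ of an element of $\Ga$. Modulo $\hbar\Ta$ it depends only on the class of $\be$ in $\Pi$. By the above description of tangles modulo $\hbar\Ta$, the map $U$ extends to an algebra morphism $\Qu \to \Ta/\hbar\Ta$, and
\begin{equation} \label{eq:push}
U(\bar{x}) = U(x)^*, \qquad U(x + \bar{x}) = T(t_x), \qquad \rho_k(\varphi) U(x) \rho_k(\varphi)^{-1} = U(\varphi_* x)
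\end{equation}
modulo $\hbar\Ta$, for any $\varphi$ supported outside the disc. The operators associated to two different points commute modulo $\hbar\Ta$.

We may also create a new pair of points by an isometry $W$ and push one of them. Closing the strand gives
\begin{equation} \label{eq:close}
W^* U(x) W = \tfrac{1}{2} T(t_x) + O(\hbar).
\end{equation}

\section{The large level limit} \label{sec:limit}

\subsection{Ultraproducts} \label{sec:ultra}

Fix a sequence of levels tending to infinity and a non-principal ultrafilter on it. All limits are taken along this ultrafilter. The ultraproduct of a family of Hilbert spaces is the space of bounded families of vectors, modulo those whose norm tends to $0$. It is a Hilbert space, on which bounded families of operators act.

\begin{lem} \label{lem:CM}
For any Hilbert spaces $K_k$, the map $f \mapsto T(f)$ extends to a $*$-representation of $C(M)$ on the ultraproduct of the $V_k \otimes K_k$.
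\end{lem}

\begin{proof}
By lemma \ref{lem:symbol} it is a $*$-representation of $R$. By (\ref{eq:close}), each $t_\be$ acts by a self-adjoint operator of norm at most $2$. So a character of the commutative $C^*$-algebra generated by $R$ gives a character of a representation $\Pi \to \SL(2,\C)$ with all its values in $[-2,2]$. This is the character of a representation in $\SU(2)$. Hence $f$ acts with norm at most $\sup_M |f|$, and $R$ is dense in $C(M)$.
\end{proof}

Thus bounded Borel functions on $M$ act, and every vector has a spectral measure on $M$. We say that a vector $\xi$ is \emph{carried by} a Borel set $B$ if $1_B \xi = \xi$.

Let $\Hi$ be the ultraproduct of the spaces $\End V_k = V_k \otimes \overline{V}_k$. The group $\Ga$ acts unitarily on $\Hi$. The algebra $C(M)$ acts by left and by right multiplication, compatibly with the action of $\Ga$. Unless otherwise stated, functions act on the left. Let $\Hi_0 \subset \Hi$ be the subspace on which the left and right actions coincide.

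\begin{theo} \label{theo:invariant}
Every $\Ga$-invariant vector of $\Hi_0$ is a multiple of the identity.
\end{theo}

The proof occupies sections \ref{sec:reducible}, \ref{sec:frequency} and \ref{sec:scalar}.

\subsection{Proofs of the results of section \ref{sec:results}}

If theorem \ref{theo:closed} fails, there is a sequence of levels tending to infinity, and traceless $X_k$ of norm one, for which the left-hand side tends to $0$. They define an invariant unit vector of $\Hi_0$ orthogonal to the identity. This contradicts theorem \ref{theo:invariant}.

If theorem \ref{theo:marked} fails, we get in the same way an invariant unit vector $\xi \in \Hi$ orthogonal to the identity. It commutes with the operators $U(\be)$, because they come from $\Ga$. By (\ref{eq:push}), it commutes with $T(t_\be)$. So $\xi \in \Hi_0$, and we have the same contradiction.

For theorem \ref{theo:classical}, it suffices to consider $f \in R$. By \cite{MaNa}, the normalized trace of $T(h)$ tends to $\int h \, d\nu$ for every $h \in R$. Let $X_k$ be the traceless part of $T(f)$. Then $\|X_k\| \to \|f\|_{L^2}$ and $\|\varphi.X_k - X_k\| \to \| f \circ \varphi^{-1} - f\|_{L^2}$, while $[T(\ga),X_k] = O(\hbar)$. We conclude with theorem \ref{theo:closed}.

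Finally, the averaging operator of the random walk is non-negative. By theorem \ref{theo:marked}, its norm on traceless endomorphisms is at most $\lambda = 1 - \ep^2/(4|\mathcal{G}|)$. Applying its $L$-th power to the projector onto $u$ and pairing with the projector onto $v$, we obtain corollary \ref{cor:random}.

\section{The reducible representations} \label{sec:reducible}

\begin{prop} \label{prop:reducible}
Every $\Ga$-invariant vector of $\Hi$ is carried by $M^*$.
\end{prop}

We cover $Z$ by sets $B$ which are fixed pointwise by certain twists. These twists shear the directions normal to $B$, which forces an invariant vector to have no spread in these directions. The uncertainty principle then forces it to vanish.

\subsection{Twists which shear the normal directions} \label{sec:shear}

Fix a disc $D$ containing $P$ and the base point. Viewing $\Si$ as a $4g$-gon with opposite sides identified, we get generators $x_1, \ldots, x_{2g}$ of $\Pi$ represented by simple loops. Any two of them meet only at the base point, where they cross, and $x_i \cdot x_j = 1$ for $i<j$. We also consider the images of this system by mapping classes supported outside $D$.

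To such a system we associate two kinds of data. Each consists of a Borel set $B \subset Z$ and finitely many simple closed curves $\ga_\iota$ disjoint from $D$. Each curve comes with a power $\tau_\iota$ of its Dehn twist and an element
$$ z_\iota = \epsilon_\iota \be_\iota - 1 \in \Qu ,$$
where $\epsilon_\iota = \pm 1$ and $\be_\iota \in \Pi$ is freely homotopic to $\ga_\iota$.

\medskip
\noindent \emph{Central data.} The set $B$ consists of one character $\chi : \Pi \to \{\pm 1\}$. For $\iota = 1, \ldots, 2g$, we take $\be_\iota = x_\iota$ and $\epsilon_\iota = \chi(x_\iota)$. The curve $\ga_\iota$ is $x_\iota$ pushed off $D$, and $\tau_\iota$ is the square of its twist.

\medskip
\noindent \emph{Non-central data.} The indices are the pairs $\iota = (i,j)$ with $i<j$. The curve $\ga_\iota$ bounds a regular neighborhood $N_\iota$ of $D \cup x_i \cup x_j$, which is a one-holed torus, and $\tau_\iota$ is its twist. We take $\epsilon_\iota = 1$ and $\be_\iota = x_i x_j x_i^{-1} x_j^{-1}$. This loop follows an arc from the base point to $\ga_\iota$, goes round $\ga_\iota$, and comes back.

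Choose $l \neq i,j$. The homology class
\begin{equation} \label{eq:class}
x_l - (x_l \cdot x_j) \, x_i + (x_l \cdot x_i) \, x_j
\end{equation}
is orthogonal to $x_i$ and $x_j$. So it is represented by a loop $c_\iota$ which leaves $N_\iota$ along the same arc, stays outside, and returns along the arc. Let $B$ be the set of reducible classes for which all the $x_i$ and all the $c_\iota$ have non-central holonomy.

\begin{lem} \label{lem:cover}
These countably many sets $B$ cover $Z$.
\end{lem}

\begin{proof}
A non-central point of $Z$ is given by a character $\chi : H_1(\Si) \to \operatorname{U}(1)$ with $\chi^2 \neq 1$. The kernel of $\chi^2$ is contained in the kernel of a non-zero morphism $\psi : H_1(\Si) \to \Z/p$, with $p$ prime. The mapping class group acts transitively on these morphisms, so we may choose the generators with $\psi(x_i) = 1$ for all $i$. The value of $\psi$ on (\ref{eq:class}) is then $-1$ if $i<l<j$, and $1$ otherwise. So $\chi^2$ is non-trivial on all the $x_i$ and $c_\iota$.
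\end{proof}

From now on we fix data of one of the two kinds. Let $\Id \subset \Qu$ be the two-sided ideal generated by the $z_\iota$. It is stable under $x \mapsto \bar{x}$. In the central case it is the kernel of $\chi : \Qu \to \R$. In the non-central case it contains $\be - 1$ for every $\be$ in the commutator subgroup. In both cases, $\tau_\iota$ fixes $B$ pointwise, and
\begin{equation} \label{eq:trivial}
\tau_\iota (x) - x \in \Id, \qquad \forall x \in \Qu .
\end{equation}

\begin{lem} \label{lem:shear}
For each $\iota$ there exist $A_\iota \in \Id$ and a central element $\kappa_\iota \in \Qu$ such that
$$ \tau_\iota^{-n} (A_\iota) \equiv A_\iota + n \kappa_\iota z_\iota \mod \Id^2, \qquad \forall n \in \Z .$$
The element $\kappa_\iota$ is a real combination of traces, and the corresponding function on $M$ vanishes nowhere on $B$.
\end{lem}

\begin{proof}
In the central case take $A_\iota = z_j$ with $j \neq \iota$. The map $\tau_\iota^{-n}$ multiplies $x_j$ on one side by $x_\iota^{\pm 2n} = (1+z_\iota)^{\pm 2n}$. So $\kappa_\iota = \pm 2$.

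In the non-central case write $a = x_i$, $b = x_j$, $c = c_\iota$, $\be = \be_\iota$, $z = z_\iota$, and take $A_\iota = ac - ca$. Let $\al$, $\varsigma$, $\zeta$ be the imaginary parts $\frac{1}{2}(x - \bar{x})$ of $x = a$, $c$, $z$. For imaginary $x$ and $y$, the element $x \cdot y = -\frac{1}{2}(xy+yx)$ is central. It follows that
\begin{equation} \label{eq:double}
[\al, [\zeta, \varsigma]] = 4 (\al \cdot \varsigma) \, \zeta - 4 (\al \cdot \zeta) \, \varsigma .
\end{equation}
Since $z + \bar{z} = - z \bar{z}$, we have $z \equiv \zeta$ modulo $\Id^2$. Since $\be^{-1} a = b a b^{-1}$, we have $\tr (\bar{z} a) = 0$, hence $\al \cdot \zeta \in \Id^2$.

The map $\tau_\iota^{-n}$ fixes $a$ and sends $c$ to $\be^{\pm n} c \be^{\mp n} \equiv c \pm n [\zeta, \varsigma]$. So the congruence holds with
$$ \kappa_\iota = \pm 4 \, \al \cdot \varsigma = \pm \bigl( \tr (ac^{-1}) - \tr (ac) \bigr) .$$
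At a reducible point where $a$ and $c$ have eigenvalues $e^{\pm i \theta}$ and $e^{\pm i \theta'}$, this function equals $\pm 4 \sin \theta \sin \theta'$. It does not vanish on $B$.
\end{proof}

\subsection{The uncertainty principle} \label{sec:uncertainty}

Create two new points $p_1$, $p_2$ in $D$. Let $W : V_k \to \tilde{V}_k$ be the corresponding isometry, and let $\tilde{\Ta}$ be the algebra of tangles acting on $\tilde{V}_k$. We denote by $U^1$ and $U^2$ the operators which push $p_1$ and $p_2$.

\begin{lem} \label{lem:uncertainty}
For any $\iota$, there are representatives $y_1, y_2 \in \tilde{\Ta}$ of $U^1(z_\iota)$ and $U^2(A_\iota)$ such that
$$ W^* [y_1, y_2] W = \hbar S ,$$
where $S \in \Sk$ has a symbol which vanishes nowhere on $B$.
\end{lem}

\begin{proof}
We choose paths which avoid $P$. The commutator of two pushes is computed by changing one crossing at each intersection point of their paths. So the left-hand side is $\hbar S$ with $S \in \Sk$, and $\si(S)$ is a sum of terms with $\pm 2i \Om$ inserted.

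To evaluate them, write $\Om = -\frac{1}{2} \sum_{m} e_m \otimes e_m$, where $e_1,e_2,e_3$ are the imaginary unit quaternions. Closing the two strands with $W$ amounts to taking the expectation in the invariant line of $\C^2 \otimes \C^2$. For quaternions $x$ and $y$, the expectation of $x \otimes y$ is $\frac{1}{2} \tr (\bar{x} y)$.

In the central case, push $p_1$ along $x_\iota$ and $p_2$ along $x_j$, the two paths meeting once. At $\chi$ all holonomies are $\pm 1$, and the expectation of $\Om$ is $-3/2$. So $\si(S)(\chi) = \pm 3i$.

In the non-central case, keep the notations of the previous proof. Push $p_1$ along the arc, round $\ga_\iota$ and back. Take the path of $p_2$ along $a$ disjoint from this path. The path of $p_2$ along $c$ meets it twice with opposite signs, when leaving and when entering $N_\iota$. Then
$$ [y_1, y_2] = \bigl[ U^2(a), [U^1(\be), U^2(c)] \bigr] .$$
On $Z$ the holonomy of $\be$ is trivial. So $\si(S)$ is there $\pm 2i$ times the expectation of $[1 \otimes a, [\Om, 1 \otimes c]]$. Using (\ref{eq:double}) with $e_m$ in place of $\zeta$, this expectation is
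$$ -\tfrac{1}{4} \sum_m \tr \bigl( \bar{e}_m [\al, [e_m, \varsigma]] \bigr) = -4 \, \al \cdot \varsigma = \pm \kappa_\iota . \qedhere$$
\end{proof}

\subsection{A weighted space} \label{sec:weighted}

Let $\tilde{\Hi}$ be the ultraproduct of the $\tilde{V}_k \otimes \overline{V}_k$. Tangles act on the first factor. The twists $\tau_\iota$ act on both factors by (\ref{eq:twist}), and $W : \Hi \to \tilde{\Hi}$ intertwines these actions. Put
$$ w_\iota = \bigl( 2 - \epsilon_\iota T(\ga_\iota) \bigr)^{1/2}, \qquad \La^2 = \hbar + \sum_\iota w_\iota^2 .$$
These operators are defined on $V_k$ and on $\tilde{V}_k$, and commute with $W$. Note that $w_\iota$ commutes exactly with $\tau_\iota$. It is a Lipschitz function of $\ell_{\ga_\iota}$, so by lemma \ref{lem:symbol} and (\ref{eq:push}),
\begin{equation} \label{eq:w}
[w_\iota, y] = O(\hbar) \quad \text{for } y \in \tilde{\Ta}, \qquad U(z_\iota)^* U(z_\iota) = w_\iota^2 + O(\hbar) .
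\end{equation}
Here and below, $U$ is either $U^1$ or $U^2$.

Let $\Do$ be the ultraproduct of the $\tilde{V}_k \otimes \overline{V}_k$ for the norm $\| \La a \|$. A family $a \in \Do$ satisfies $\|a\| = O(\hbar^{-1/2})$, so an operator which is $O(\hbar)$ sends it to $0$ in $\tilde{\Hi}$.

\begin{lem} \label{lem:weighted}
\begin{enumerate}
\item[(i)] The algebra $\tilde{\Ta}$ and the bounded Borel functions on $M$ act on $\Do$.
\item[(ii)] For $x \in \Id$, the operator $U(x) \La^{-1}$ is bounded. The resulting map $U(x) : \Do \to \tilde{\Hi}$ commutes with Borel functions. If $x \in \Id^2$, it vanishes on $1_B \Do$.
\item[(iii)] If $y \in \tilde{\Ta}$ represents $U(x)$ with $x \in \Id$, then $\La y \La^{-2}$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
The map $a \mapsto (\hbar^{1/2} a, (w_\iota a)_\iota)$ embeds $\Do$ isometrically in a finite power of $\tilde{\Hi}$. By (\ref{eq:w}), $\La y \La^{-1}$ is bounded for $y \in \tilde{\Ta}$, and this embedding commutes with $y$. Its image is closed and stable under $R$, hence under Borel functions. This proves (i).

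By (\ref{eq:w}), $U(z_\iota) \La^{-1}$ is bounded, and the same follows for any $x \in \Id$. The map $U(x)$ commutes with $R$ by lemma \ref{lem:symbol}. The symbol of $w_\iota^2$ vanishes on $B$, so $U(\Id)$ vanishes on $1_B \tilde{\Hi}$. As $U(\Id)$ sends $1_B \Do$ into $1_B \tilde{\Hi}$, this proves (ii).

Finally,
$$ \La y \La^{-2} = \La^{-1} y + \La^{-1} [\La^2, y] \La^{-2} .$$
The first term is bounded, by (ii) applied to $\bar{x}$. The second one is bounded because $[\La^2, y] = \sum_\iota \bigl( w_\iota O(\hbar) + O(\hbar) w_\iota \bigr)$ and $\La^2 \geqslant \hbar$.
\end{proof}

\subsection{Dispersion}

\begin{lem} \label{lem:dispersion1}
Let $\eta \in \tilde{\Hi}$ be carried by $B$ and fixed by all the $\tau_\iota$. Then $\eta$ is orthogonal to $U(x) \Do$ for every $x \in \Id$.
\end{lem}

\begin{proof}
Fix $\iota$ and drop it from the notations. We claim that for all $u,u' \in \tilde{V}_k \otimes \overline{V}_k$,
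\begin{equation} \label{eq:swap}
| \langle U(A) u, U(z) u' \rangle | \leqslant C \bigl( \| w u \| + \hbar^{1/2} \| u \| \bigr) \| \La u' \| .
\end{equation}
The point is that the large weight $\La$ falls on $u'$ only. Errors $O(\hbar) \|u\| \|u'\|$ are absorbed by the right-hand side. In $\Qu$ we have
$$ \bar{z} A = \tr (A \bar{z}) - \bar{A} z .$$
The second term contributes $\langle U(z) u, U(A) u' \rangle$, which satisfies the bound by (\ref{eq:w}) and lemma \ref{lem:weighted}. For the first term, create one more pair of points in $D$ by an isometry $W'$, and let $U'$ push one of them. By (\ref{eq:close}), this term contributes $2 \langle U'(\bar{z}) W' u, U'(\bar{A}) W' u' \rangle$. It is bounded in the same way, since $W'$ commutes with $w$ and $\La$. This proves (\ref{eq:swap}).

Let $a \in 1_B \Do$. Apply (\ref{eq:swap}) to $u = \tau^n a$ and $u' = \kappa a$. Since $\tau$ is unitary and commutes with $w$, the right-hand side is bounded independently of $n$. For each fixed $n$, by (\ref{eq:push}) and lemmas \ref{lem:shear} and \ref{lem:weighted}, we have in $\tilde{\Hi}$
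$$ U(A) \tau^n a = \tau^n U(\tau^{-n} A) a = \tau^n \bigl( U(A) a + n \, b \bigr), \qquad b = U(z) \kappa a .$$
Therefore $\langle \tau^n b, b \rangle = O(1/n)$. By the mean ergodic theorem, $b$ is orthogonal to all the vectors fixed by $\tau$.

Since $\kappa$ does not vanish on $B$, the vectors $\kappa a$ are dense in $1_B \Do$. So $\eta$ is orthogonal to $U(z) 1_B \Do$. Being carried by $B$, it is orthogonal to $U(z) \Do$.

It remains to pass from the $z_\iota$ to the ideal they generate. For $x \in \Qu$, the operator $U(x)$ preserves $\Do$. By (\ref{eq:trivial}), it commutes with the $\tau_\iota$ on $1_B \tilde{\Hi}$. So $U(x)^* \eta$ satisfies the same assumptions as $\eta$, and $\eta$ is orthogonal to $U(x z_\iota x') \Do$ for all $x, x' \in \Qu$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:reducible}]
Let $\xi \in \Hi$ be invariant and let $\eta = 1_B \xi$. By lemma \ref{lem:cover}, it suffices to show that $\eta = 0$. For every $f \in C(M)$, the vector $W f \eta$ satisfies the assumptions of lemma \ref{lem:dispersion1}, because the $\tau_\iota$ fix $B$ pointwise.

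Let $E$ be the operator on $\Hi$ defined by $\hbar \La^{-2}$. Take $y_1$, $y_2$, $S$ as in lemma \ref{lem:uncertainty}, and let $v \in \Hi$. By lemma \ref{lem:weighted} (iii), the families $y_1 W \La^{-2} v$ and $y_2 W \La^{-2} v$ belong to $\Do$. Applying lemma \ref{lem:dispersion1} to each of the two points, we get
$$ \langle S E v, f \eta \rangle = \langle y_1 y_2 W \La^{-2} v, W f \eta \rangle - \langle y_2 y_1 W \La^{-2} v, W f \eta \rangle = 0 .$$
So $E$ vanishes on $\overline{\si(S)} f \eta$ for every $f$. Since $\si(S)$ does not vanish on $B$, the vector $\eta$ is a limit of such vectors. Hence $E \eta = 0$.

Now $\La^2 = \sum_\iota U(z_\iota)^* U(z_\iota) + O(\hbar)$ on $\tilde{V}_k$. Applied to $W\La^{-2} \eta$, the error term has norm $O(\| E \eta \|)$, so it vanishes in the limit. Thus
$$ \| \eta \|^2 = \sum_\iota \langle U(z_\iota)^* \, U(z_\iota) W \La^{-2} \eta , W \eta \rangle .$$
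Each term is zero by lemma \ref{lem:weighted} (iii) and lemma \ref{lem:dispersion1}.
\end{proof}

\section{Frequencies} \label{sec:frequency}

In this section, $F$ is a finite set of simple closed curves of $\Si \setminus P$, none of which is contractible in $\Si$.

\begin{prop} \label{prop:frequency}
Let $\xi \in \Hi_0$ be $\Ga$-invariant. Its spectral measure is absolutely continuous with respect to $\nu$. Moreover $\xi$ is represented by a family $(X_k)$ such that
$$ \| [T(\ga), X_k] \| = o(\hbar), \qquad \forall \ga \in F .$$
\end{prop}

We may enlarge $F$, so we assume that its trace functions generate $R$.

\subsection{The frequency operator} \label{sec:freq-op}

For $S \in \Sk$, let $\de_S$ be the operator $X \mapsto [S,X]$ on $\End V_k$. We write $\de_\ga$ when $S = T(\ga)$; this operator is self-adjoint. We now give $\La$ and $\Do$ a new meaning. Put
$$ \La^2 = \hbar^2 + \sum_{\ga \in F} \de_\ga^2 .$$
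The kernel of $\La$ in $\Hi$ is $\Hi_0$. Let $\Do$ be the ultraproduct of the $\End V_k$ for the norm $\| \La a \|$, and let $\Do_0$ be the subspace of those $a$ for which $\La^2 a \to 0$.

\begin{lem} \label{lem:elliptic}
Let $S \in \Sk$.
\begin{enumerate}
\item[(i)] The operators $\de_S \La^{-1}$ and $\La \de_S \La^{-2}$ are bounded.
\item[(ii)] The space $\Do$ is preserved by $\Ga$, and by left and right multiplication by $\Ta$.
\item[(iii)] We have $\de_S \Do_0 \subset \Hi_0$ and $\de_S \La^{-2} \Hi_0 \subset \Do_0$.
\end{enumerate}
\end{lem}

\begin{proof}
By lemma \ref{lem:symbol}, $S$ is a polynomial in the $T(\ga)$, $\ga \in F$, up to $O(\hbar)$. The first bound follows from the Leibniz rule. Writing $[T(\ga), S] = \frac{\hbar}{i} S_\ga$, we have
\begin{equation} \label{eq:comm}
[\La^2, \de_S] = \frac{\hbar}{i} \sum_{\ga \in F} \bigl( \de_\ga \de_{S_\ga} + \de_{S_\ga} \de_\ga \bigr) .
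\end{equation}
So $\La^{-1} [\La^2, \de_S] \La^{-1} = O(\hbar)$. Since $\La \geqslant \hbar$, the operator
$$\La \de_S \La^{-2} = \La^{-1} \de_S + \La^{-1} [\La^2, \de_S] \La^{-2}$$
is bounded. Assertion (ii) holds because $\Ga$ normalizes $\Sk$ and $[\Sk, \Ta] \subset \hbar\Ta$.

By (i), $\| \La \de_S a \| \leqslant C \| \La^2 a \|$, which gives the first part of (iii). If $v \in \Hi_0$ and $a = \de_S \La^{-2} v$, then $a \in \Do$ by (i), and $\La^2 a = \de_S v + [\La^2, \de_S] \La^{-2} v$. The first term tends to $0$, and the second one is $O(\hbar)$ by (\ref{eq:comm}) and (i).
\end{proof}

Let $\be$ and $\ga$ be simple closed curves. Write $T(\be) = \sum_j T_j$, where $T_j$ increases $n_\ga$ by $j$. The next lemma controls each component separately.

\begin{lem} \label{lem:components}
Let $\chi \in C_c^\infty(0,\pi)$. There are finitely many $S_r \in \Sk$, supported in a neighborhood of $\be \cup \ga$, such that for $k$ large, for all $j$ and for all $X \in \End V_k$,
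$$ \| [T_j \chi(\ell_\ga), X] \| \leqslant C \Bigl( \| \de_\ga X \| + \sum_r \| \de_{S_r} X \| \Bigr) .$$
\end{lem}

\begin{proof}
Put $S_0 = T(\be)$ and $S_{r+1} = \hbar^{-1} [T(\ga), S_r]$. Then $S_r = \sum_j T_j \lambda_j(\ell_\ga)^r$, where
$$ \lambda_j(\ell) = \hbar^{-1} \bigl( 2 \cos (\ell + j \hbar) - 2 \cos \ell \bigr) = -2j \sin \ell + O(\hbar) .$$
The $\lambda_j$ are uniformly distinct on the support of $\chi$. Inverting a Vandermonde matrix, we get $T_j \chi(\ell_\ga) = \sum_{r \leqslant 2J} S_r \, p_{jr}(T(\ga))$ with uniformly bounded and uniformly Lipschitz functions $p_{jr}$. In an eigenbasis of $T(\ga)$ one sees that $\| [p(T(\ga)), X] \| \leqslant \operatorname{Lip}(p) \| \de_\ga X \|$. We conclude with the Leibniz rule.
\end{proof}

\subsection{Dispersion} \label{sec:disp2}

For $\ga \in F$, let $C_\ga \subset M^*$ be the critical set of $t_\ga$. It contains the points of $M^*$ where $t_\ga = \pm 2$. It is $\tau_\ga$-invariant, and it is $\nu$-null by (M1) and (M3).

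\begin{lem} \label{lem:dispersion2}
Let $\ga \in F$ and $a \in \Do_0$. The orthogonal projection of $\de_\ga a \in \Hi$ onto the vectors fixed by $\tau_\ga$ is carried by $C_\ga \cup Z$.
\end{lem}

\begin{proof}
Write $\ell = \ell_\ga$ and $u = \de_\ga a \in \Hi_0$. Let $\tau$ be the action of $\tau_\ga$ on $\End V_k$, and let $\mathcal{K} \subset \Hi$ be the closure of $\de_\ga \Do + \hbar \Do$. This space contains $u$ and is stable under $\tau^{\pm 1}$. It is stable under $C(M)$, because $S \de_\ga a' = \de_\ga (Sa') - \frac{\hbar}{i} S_\ga a'$.

Fix $\be \in F$ and a real function $\chi \in C_c^\infty(0,\pi)$. Put $a_1 = \chi(\ell) \, a \, \chi(\ell)$, which belongs to $\Do$ by lemma \ref{lem:symbol} (iii). We estimate $\de_\be \tau^n a_1$ in two ways.

\medskip
\noindent \emph{A weak bound.} Let $a' \in \Do$. We have $[\de_\be, \de_\ga] = \hbar \de_S$ for some $S \in \Sk$, and $\tau$ commutes with $\de_\ga$. Hence
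\begin{align*}
\langle \de_\be \tau^n a_1, \de_\ga a' \rangle &= \langle \tau^n \de_\ga a_1, \de_\be a' \rangle + \langle \tau^n \hbar a_1, \de_S a' \rangle , \\
\langle \de_\be \tau^n a_1, \hbar a' \rangle &= \langle \tau^n \hbar a_1, \de_\be a' \rangle .
\end{align*}
Both expressions are bounded independently of $n$.

\medskip
\noindent \emph{Linear growth.} By (\ref{eq:twist}),
$$ \rho_k(\tau_\ga)^{-n} \, T_j \, \rho_k(\tau_\ga)^n = T_j e_j^n, \qquad e_j = \exp \bigl( -i (j \ell + j^2 \hbar/2) \bigr) .$$
Therefore
$$ \tau^{-n} \de_\be \tau^n a_1 = \sum_j [T_j, a_1] \, e_j^n + \sum_j T_j \, [e_j^n, a_1] .$$
For $k$ large, $[T_j, a_1] = [T_j \chi_1(\ell), a_1]$, where $\chi_1 \in C_c^\infty(0,\pi)$ equals $1$ near the support of $\chi$. By lemma \ref{lem:components}, the first sum is bounded independently of $n$.

Let $d$ be the operator $X \mapsto [\ell, X]$. Taylor's formula gives
$$ [e_j^n, a_1] = - i n j \, e_j^n \, d a_1 + O \bigl( n^2 \| d^2 a_1 \| \bigr) .$$
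On the support of $\chi$, differences of $\ell$ are comparable to differences of $2\cos \ell$. So $\| d^2 a_1 \| \leqslant C \| \de_\ga u \|$, which tends to $0$. For each fixed $n$ we thus have in $\Hi$
$$ \de_\be \tau^n a_1 = - i n \, G \, \tau^n (d a_1) + O(1), \qquad G = \sum_j j T_j ,$$
with a remainder bounded independently of $n$.

In $\Hi$, the operator $\ell$ acts as the function $\arccos (t_\ga/2)$. Since $u \in \Hi_0$, we have $d a_1 = - \chi(\ell)^2 (2 \sin \ell)^{-1} u$. Moreover $[T(\ga), T(\be)] = -2 \hbar \, G \sin \ell + O(\hbar^2)$, so $G \sin \ell$ acts as $\frac{i}{2} \{ t_\ga, t_\be \}$. We obtain
$$ \de_\be \tau^n a_1 = - n \, h \, \tau^n u + O(1), \qquad h = \frac{\chi(\ell)^2 \{ t_\ga, t_\be \}}{4 \sin^2 \ell} \in C(M) .$$

\medskip
\noindent \emph{Conclusion.} Comparing the two estimates, we see that $\langle h \tau^n u, w \rangle \to 0$ as $n \to \infty$, for every $w \in \mathcal{K}$. Let $u_0$ be the projection of $u$ onto the fixed vectors. By the mean ergodic theorem, $h u_0$ belongs to $\mathcal{K}$ and is orthogonal to $\mathcal{K}$. So $h u_0 = 0$ for all $\be$ and $\chi$. By (M1) and (M2), at each point of $M^* \setminus C_\ga$ one of these functions $h$ is non-zero.
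\end{proof}

\subsection{The critical sets} \label{sec:critical}

Let $\Hi_f$ be the closure of $\hbar \Do$ in $\Hi$. Its vectors are those of finite frequency. By lemma \ref{lem:elliptic}, the projection onto $\Hi_f$ commutes with $\Ga$ and with both actions of $C(M)$.

\begin{lem} \label{lem:critical}
\begin{enumerate}
\item[(i)] The spectral measure of any vector of $\Hi_f$ is absolutely continuous on $M^*$.
\item[(ii)] For $\ga \in F$ and $a \in \Do_0$, we have $1_{C_\ga} \de_\ga a \in \Hi_f$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) It suffices to consider $w = \hbar a$ with $a \in \Do$. Let $m$ be its spectral measure. For $f \in R$ and $\ga \in F$, we have $[T(\ga), T(f)] w = \de_\ga (T(f) w) - T(f) \de_\ga w$. Pairing with $w$ and dividing by $\hbar$, we get
$$ \Bigl| \int \{ t_\ga, f \} \, dm \Bigr| \leqslant 2 \| \de_\ga a \| \, \| w \| \, \sup |f| .$$
By polynomial approximation in $\R^F$, this extends to $f \in C_c^\infty(M^*)$. The Hamiltonian vector fields of the $t_\ga$ span $TM^*$. So the first derivatives of $m$ in any chart are measures, and $m$ has a locally integrable density.

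(ii) For $\be \in F$, let $u_\be \in \Hi_0$ be the component of $\de_\be a$ orthogonal to $\Hi_f$. Let $r$ be a polynomial relation among the $t_\be$. Ordering its monomials and substituting the $T(\be)$, we get an operator $\hbar y$ with $y \in \Ta$, by lemma \ref{lem:symbol}. Its commutator with $a$ belongs to $\hbar \Do$. By the Leibniz rule,
$$ \sum_{\be \in F} (\partial_\be r) \, u_\be = 0 .$$
By (M2), near any point of $M^*$ there are relations whose differentials form a basis of the conormal spaces. On $C_\ga$, the coordinate covector of index $\ga$ is conormal. So it is locally a combination of these differentials with continuous coefficients. Hence $1_{C_\ga} u_\ga = 0$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:frequency}]
By proposition \ref{prop:reducible}, $\xi$ is carried by $M^*$. Let $\ga \in F$ and $a \in \Do_0$. Both $\xi$ and $1_{C_\ga} \xi$ are fixed by $\tau_\ga$, so lemma \ref{lem:dispersion2} gives
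$$ \langle \de_\ga a, \xi \rangle = \langle \de_\ga a, 1_{C_\ga} \xi \rangle .$$
Write $\xi = \xi_f + \xi_\infty$ with $\xi_f \in \Hi_f$ and $\xi_\infty \perp \Hi_f$. By lemma \ref{lem:critical}, we have $1_{C_\ga} \xi_f = 0$ and $\langle 1_{C_\ga} \de_\ga a, \xi_\infty \rangle = 0$. So $\xi$ is orthogonal to $\de_\ga \Do_0$.

By lemma \ref{lem:elliptic} (iii) we may take $a = \de_\ga \La^{-2} \xi$. Summing over $\ga \in F$, we get $\langle (1-E) \xi, \xi \rangle = 0$, where $E = \hbar^2 \La^{-2}$. Since $0 \leqslant E \leqslant 1$, this means $E \xi = \xi$. In particular $\xi \in \Hi_f$, so its spectral measure is absolutely continuous.

Finally, if $(Y_k)$ represents $\xi$, then so does $X_k = E Y_k$, and
$$ \hbar^{-2} \sum_{\ga \in F} \| \de_\ga X_k \|^2 = \langle E (1-E) Y_k, Y_k \rangle \longrightarrow 0 . \qedhere$$
\end{proof}

\section{Operators of zero frequency} \label{sec:scalar}

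\subsection{A pants decomposition} \label{sec:pants}

Choose a pants decomposition $\mathcal{P}$ of $\Si$ whose dual graph is a tree with $g$ loops attached. It has $g$ non-separating curves and $2g-3$ separating ones. We arrange that $P$ lies in a single pair of pants $Q$.

For $n = (n_e)_{e \in \mathcal{P}}$, let $V_k(n)$ be the joint eigenspace of the operators $n_e$. Its dimension is at most $2^s$. It is zero unless $n_e$ is odd for every separating $e$. The points $n$ satisfying this condition form an affine lattice. It is generated by the steps $v_e$, where $v_e$ adds $1$ to $n_e$ if $e$ is non-separating and adds $2$ otherwise.

Let $\theta : M \to [0,\pi]^{\mathcal{P}}$ have components $\arccos (t_e/2)$. Let $\Delta$ be the open convex polytope defined by the inequalities
\begin{equation} \label{eq:triangle}
| \theta_1 - \theta_2 | < \theta_3 < \min ( \theta_1 + \theta_2, \, 2 \pi - \theta_1 - \theta_2 )
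\end{equation}
for the three cuffs of each pair of pants. The image of $\theta$ lies in $\overline{\Delta}$. On $\theta^{-1}(\partial \Delta)$, one of the functions $4 - t_1^2 - t_2^2 - t_3^2 + t_1 t_2 t_3$ vanishes, so this set is $\nu$-null.

Let $K \subset \Delta$ be a closed cube with sides parallel to the axes. If $k$ is large and $n$ is a lattice point with $\hbar n \in K$, the fusion rules give $\dim V_k(n) = 2^s$.

For each $p \in P$, consider the two operators which push $p$ along two cuffs of $Q$, with paths inside $Q$. They preserve each $V_k(n)$. Let $\mathcal{U}$ be the set of these $2s$ operators.

\begin{lem} \label{lem:fiber}
There is a constant $C$ such that for $k$ large, $\hbar n \in K$ and $Y \in \End V_k(n)$, we have in Hilbert-Schmidt norm
$$ \| Y - 2^{-s} (\tr Y) \operatorname{id} \| \leqslant C \sum_{U \in \mathcal{U}} \| [U,Y] \| .$$
\end{lem}

\begin{proof}
Otherwise, identify $V_k(n)$ with $\C^{2^s}$ and extract a subsequence along which $\hbar n$ and all the $U$ converge. We get a non-zero traceless matrix commuting with the limits.

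Let $u$, $u'$ be the two limits associated to one point $p$. By (\ref{eq:push}), the matrices $u + u^{-1}$, $u' + u'^{-1}$ and $uu' + (uu')^{-1}$ are the scalars $2\cos \theta_1$, $2\cos \theta_2$ and $2\cos \theta_3$ of the three cuffs. So $u - u^{-1}$ and $u' - u'^{-1}$ satisfy the Clifford relations of a quadratic form of rank two, which is non-degenerate by (\ref{eq:triangle}). They generate a copy of $\End \C^2$. The $s$ copies commute, so they generate an algebra of dimension $4^s$, which is all of $\End \C^{2^s}$. This is a contradiction.
\end{proof}

\subsection{Proof of theorem \ref{theo:invariant}}

For each $e \in \mathcal{P}$, choose a cuff of $Q$ which is not a side of $e$. Cut off the marked points one at a time, by curves of $Q$ parallel in $\Si$ to this cuff. This gives a pants decomposition of $(\Si,P)$, and an orthonormal basis $\phi_{n,m}$ of $V_k(n)$ for $\hbar n \in K$. The index $m \in \{\pm 1\}^s$ records the successive differences of colors.

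The pants of this decomposition adjacent to $e$ form a one-holed torus or a four-holed sphere without marked points. Let $\be_e$ be a dual curve to $e$ in this subsurface. Let $T_+^e$ be the component of $T(\be_e)$ which moves $n$ by $v_e$. By appendix \ref{sec:coefficients},
\begin{equation} \label{eq:shift}
T_+^e \phi_{n,m} = A_e(n,m) \, \phi_{n+v_e,m}, \qquad |A_e(n,m)| \geqslant c > 0
\end{equation}
for $\hbar n \in K$ and $k$ large.

Let $\xi \in \Hi_0$ be invariant. The elements $S_r$ given by lemma \ref{lem:components} for the pair $(\be_e, e)$ are polynomials in curves of the above subsurface. We discard the trivial curves, which act as scalars; the others are not contractible in $\Si$. Apply proposition \ref{prop:frequency} to a set $F$ containing $\mathcal{P}$ and all these curves. Let $(X_k)$ be the resulting family. Denote by $X(n) \in \End V_k(n)$ its diagonal blocks and by $\Pi_K$ the projector onto the sum of the $V_k(n)$ with $\hbar n \in K$. In what follows, sums run over the lattice points with $\hbar n \in K$.

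First, on a block joining $n$ to $n'$, with $\hbar n \in K$ and $n_e \neq n'_e$, the operator $\de_e$ is a scalar of modulus at least $c\hbar$. Since $\| \de_e X_k \| = o(\hbar)$, we get
$$ \Bigl\| \Pi_K X_k -  \sum_n X(n) \Bigr\| \to 0 .$$

Second, $X_k$ commutes with $\mathcal{U}$ up to $o(1)$, because $\xi$ is invariant. Put $x(n) = 2^{-s} \tr X(n)$. By lemma \ref{lem:fiber}, we may replace $X(n)$ by $x(n) \operatorname{id}$ in the last formula. There is nothing to do here when $s=0$.

Third, choose $\chi \in C_c^\infty(0,\pi)$ equal to $1$ near the projections of $K$. By lemma \ref{lem:components}, $\| [T_+^e \chi(\ell_e), X_k] \| = o(\hbar)$. The block of this commutator from $n$ to $n+v_e$ is
$$T_+^e X(n) - X(n+v_e) T_+^e .$$
We take its diagonal entries in the basis (\ref{eq:shift}), divide by $A_e(n,m)$ and average over $m$. This gives
$$ \frac{1}{\dim V_k} \sum_{n} | x(n+v_e) - x(n) |^2 = o(\hbar^2), \qquad \forall e \in \mathcal{P} .$$
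The lattice points with $\hbar n \in K$ form a box of side $O(\hbar^{-1})$. By the discrete Poincar\'e inequality, there are numbers $c_k$ such that
$$ \| \Pi_K X_k - c_k \Pi_K \| \to 0 .$$

The norm of $\Pi_K$ is bounded below, since $\dim V_k \leqslant 2^s k^{3g-3}$. So $c_k$ has a finite limit. Cubes with overlapping interiors give the same limit, and $\Delta$ is connected. Hence there is $c \in \C$ such that $\xi - c \operatorname{id}$ is carried by $\theta^{-1}(\partial \Delta)$. This vector is invariant and belongs to $\Hi_0$, so its spectral measure is absolutely continuous by proposition \ref{prop:frequency}. As $\theta^{-1}(\partial \Delta)$ is $\nu$-null, we conclude that $\xi = c \operatorname{id}$. \qed

\appendix

\section{Matrix coefficients of the dual curves} \label{sec:coefficients}

We recall the two formulas used in (\ref{eq:shift}). They follow from the fusion rules of \cite{MaVo}; see \cite{MaPa} for the computation in orthonormal bases. Colors are labelled by their dimension, and $\langle x \rangle = \sin (\hbar x)$.

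In a one-holed torus with boundary color $a$, the dual curve changes the inner color by $\pm 1$. Its coefficient $A$ from $n$ to $n+1$ satisfies
$$ |A|^2 = \frac{ \langle n + \frac{a+1}{2} \rangle \langle n - \frac{a-1}{2} \rangle }{ \langle n \rangle \langle n+1 \rangle } .$$

In a four-holed sphere, let the inner curve separate the boundary colors $a,b$ from $c,d$. The dual curve changes the inner color by $0$ or $\pm 2$. Its coefficient $A$ from $n$ to $n+2$ satisfies
$$ |A|^2 = \frac{ 16 \, p(a,b) \, p(c,d) }{ \langle n \rangle \langle n+1 \rangle^2 \langle n+2 \rangle } ,$$
where
$$ p(a,b) = \Bigl\langle \frac{a+b+n+1}{2} \Bigr\rangle \Bigl\langle \frac{a+b-n-1}{2} \Bigr\rangle \Bigl\langle \frac{a-b+n+1}{2} \Bigr\rangle \Bigl\langle \frac{b-a+n+1}{2} \Bigr\rangle .$$

Suppose that the colors multiplied by $\hbar$ stay within $O(\hbar)$ of a compact set on which (\ref{eq:triangle}) holds. Then for $k$ large, every factor is bounded below by a positive constant.

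\section{Index}

\noindent Classical data:
\begin{tabbing}
\indent \= \hspace{3cm} \= \kill
\> $M$, $Z$, $M^*$ \> moduli space, reducible and irreducible loci; \ref{sec:results}, \ref{sec:moduli} \\
\> $\nu$, $t_\ga$, $R$ \> Liouville measure, trace functions and their algebra; \ref{sec:results} \\
\> $\Pi$, $\Qu$ \> fundamental group and quotient of its group algebra; \ref{sec:moduli}, \ref{sec:push} \\
\> $B$, $z_\iota$, $\Id$ \> subset of $Z$, normal directions and their ideal; \ref{sec:shear}
\end{tabbing}

\noindent Operators and limit spaces:
\begin{tabbing}
\indent \= \hspace{3cm} \= \kill
\> $\Ta$, $\Sk$, $\si$ \> tangle operators, link operators, symbol; \ref{sec:operators} \\
\> $n_\ga$, $\ell_\ga$ \> color operator and its rescaling; \ref{sec:operators} \\
\> $U$, $W$ \> pushing a point, creating a pair; \ref{sec:push} \\
\> $\Hi$, $\Hi_0$ \> limit of $\End V_k$ and its diagonal part; \ref{sec:ultra} \\
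\> $\La$, $\Do$ \> weight and weighted space; \ref{sec:weighted}, then \ref{sec:freq-op} \\
\> $\de_S$, $\Hi_f$ \> commutator with $S$, vectors of finite frequency; \ref{sec:freq-op}, \ref{sec:critical}
\end{tabbing}

\end{document}
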